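# The half-space directed landscape is determined by its bulk

Claude

*Autonomous unpublished manuscript*

**Abstract.** We show that, for every boundary parameter, the half-space directed landscape of Dauvergne and Zhang is a function of the full-space directed landscape, and we give a formula for this function. Consequently, half-space exponential last passage percolation converges jointly in all boundary parameters, together with the full-space model, and the randomness of the diagonal weights disappears in the limit.

We also characterize the half-space landscape by its bulk and the invariance of Brownian motion. As an application, we prove that it is the scaling limit of the half-space log-gamma polymer throughout the critical window.

## 1. Introduction

Planar random metrics and directed polymers in the Kardar–Parisi–Zhang (KPZ) class are believed to share one scaling limit, the directed landscape $\mathcal L$ of [DOV]. Its marginals describe the KPZ fixed point [MQR]. Convergence is known for several solvable models, among them exponential last passage percolation (LPP) [DV] and the log-gamma polymer [Z1].

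If paths are confined to a half-plane whose boundary carries its own weights, there is a phase transition in the strength of those weights [BR, BBCS]. Building on the formulas of [Zh], Dauvergne and Zhang [DZ] proved that half-space exponential LPP has a scaling limit for each fixed boundary parameter $\rho\in[-\infty,\infty)$. They asked whether these limits exist jointly, whether the boundary contributes any randomness, and whether they are functions of $\mathcal L$. They also left open convergence at positive temperature.

Since then, Chen [Ch] has obtained the same limit for half-space polynuclear growth. Syed [Sy] has used the RSK correspondence to build a sheet with the law of the $\rho=0$ half-space sheet from an extended full-space Airy sheet. That construction does not identify the joint limit of models with shared weights. For the half-space log-gamma polymer, the known results include one-point limits [IMS, ZZ], tightness of the profile started from the boundary [BCD], and convergence to $\mathcal L$ far from the boundary [Z2].

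Here we answer the three questions above and prove convergence of the log-gamma polymer. We first state the results and then describe the two main ingredients.

### 1.1 The half-space landscapes as functions of $\mathcal L$

#### 1.1.1 Joint convergence

Let $X$ be a field of i.i.d. $\operatorname{Exp}(1)$ weights on $\mathbb Z^2$. Let $X_\alpha$ be its restriction to $\{i\ge j\}$, with the diagonal weights divided by $\alpha$. Write $X(u;v)$ and $X_\alpha(u;v)$ for last passage times along up-right paths in the two domains. We omit the weight of the first vertex, which does not affect any limit. With $(x,s)_n=(\lfloor ns+2^{5/3}n^{2/3}x\rfloor,\lfloor ns\rfloor)$, set
$$\mathcal L_n(x,s;y,t)=\frac{X((x,s)_n;(y,t)_n)-4n(t-s)-2^{8/3}n^{2/3}(y-x)}{2^{4/3}n^{1/3}}.$$
For $\rho\in[-\infty,\infty)$, define $\mathcal L_n^\rho$ on $\mathbb H^2_\uparrow=\{(x,s;y,t):x,y\ge0,\ s<t\}$ by the same formula, using $X_\alpha$ with $\alpha=\min(1,\frac12-2^{-4/3}\rho n^{-1/3})$. By [DZ, Theorem 1.1], $\mathcal L_n^\rho$ converges in law for each $\rho$. We call any random function with the limiting law a **$\rho$-landscape**.

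The length of a continuous path $\pi:[s,t]\to\mathbb R$ in a landscape $M$ is
$$\|\pi\|_M=\inf_{s=t_0<\dots<t_k=t}\ \sum_{i}M(\pi(t_{i-1}),t_{i-1};\pi(t_i),t_i).$$
For $x,y>0$, let $M^\circ(x,s;y,t)$ be the supremum of $\|\pi\|_M$ over strictly positive paths from $(x,s)$ to $(y,t)$. We call $M^\circ$ the **bulk** of $M$.

**Theorem 1.1.** *There is a random continuous function $(\rho,u)\mapsto\mathcal L^\rho(u)$ on $[-\infty,\infty)\times\mathbb H^2_\uparrow$, measurable with respect to $\mathcal L$, with the following properties.*

1. *The pair $(\mathcal L_n,(\mathcal L_n^\rho)_\rho)$ converges in law to $(\mathcal L,(\mathcal L^\rho)_\rho)$, uniformly on compact sets in all variables, including $\rho$.*
2. *Fix $\rho$, and define $\tilde{\mathcal L}^\rho_n$ after resampling all diagonal weights. Then $\tilde{\mathcal L}_n^\rho-\mathcal L_n^\rho\to0$ in probability, uniformly on compact sets.*
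3. *For each $\rho$, almost surely $(\mathcal L^\rho)^\circ=\mathcal L^\circ=\mathcal L^{-\infty}$ on $\{x,y>0\}$. Moreover, $\mathcal L^\rho$ is a measurable function of $\mathcal L^\circ$. In particular, each $\mathcal L^\rho$ determines all the others.*

From now on $\mathcal L^\rho$ denotes this function of $\mathcal L$.

**Corollary 1.2.** *Let $\rho\le\rho'$, and let $M,M'$ be a $\rho$-landscape and a $\rho'$-landscape on one probability space. Suppose that $M\le M'$, or that $(M'-M)(x,s;y,t)$ is nonincreasing in $x$ and $y$. Then $(M,M')$ has the law of $(\mathcal L^\rho,\mathcal L^{\rho'})$.*

These results solve Problems 8.1–8.3 of [DZ] and show that both functions sought in Problem 8.4 exist.

#### 1.1.2 A formula

Fix $\rho\in\mathbb R$. Let $\epsilon=1/k!$ and $t_i=i\epsilon$, so that every rational time is eventually a grid time. Let $W_i$, $i\in\mathbb Z$, be independent Brownian motions of diffusivity $2$, independent of $\mathcal L$. Write $z^\pm=\max(\pm z,0)$, and define
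$$R^\epsilon(x,t_a;y,t_b)=\sup\sum_{i=a}^{b-1}\Big[\mathcal L(z_i,t_i;z_{i+1}^+,t_{i+1})+W_i(z_i^-)+2\rho z_i^-\Big],\tag{1.1}$$
where the supremum is over $z_a,\dots,z_b\in\mathbb R$ with $z_a^+=x$ and $z_b=y$.

**Theorem 1.3.** *For every $u\in\mathbb Q^4\cap\mathbb H^2_\uparrow$, we have $R^\epsilon(u)\to\mathcal L^\rho(u)$ in probability as $k\to\infty$.*

In particular, the limit does not depend on the $W_i$. The parameter $\rho$ multiplies $2\sum z_i^-$, which plays the role of a boundary local time.

#### 1.1.3 Positive temperature

Fix $\theta>0$ and let $w$ be an i.i.d. $\operatorname{Gamma}^{-1}(2\theta)$ field on $\mathbb Z^2$. Let $Z(u;v)$ be the sum over up-right paths from $u$ to $v$ of the product of the weights, omitting $w(u)$. For $a<\theta$, define $Z^a$ using paths in $\{i\ge j\}$ and new independent diagonal weights of law $\operatorname{Gamma}^{-1}(\theta-a)$, coupled to increase with $a$.

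Let $\psi=\Gamma'/\Gamma$ and $\beta=(-\psi''(\theta)n)^{1/3}$. Put $[x,s]=\lfloor ns\rfloor(1,1)+\lfloor\beta^2x/\psi'(\theta)\rfloor(1,-1)$ and
$$\mathcal P_n(x,s;y,t)=\beta^{-1}\Big(\log Z([x,s];[y,t])+2\psi(\theta)(\lfloor nt\rfloor-\lfloor ns\rfloor)\Big).$$
Define $\mathcal P_n^\rho$ in the same way from $Z^{\rho/\beta}$. Define $\mathcal P_n^{-\infty}$ from $Z^a$ with any fixed $a<0$.

**Theorem 1.4.** *The pair $(\mathcal P_n,(\mathcal P_n^\rho)_{\rho\in\mathbb R})$ converges in law to $(\mathcal L,(\mathcal L^\rho)_{\rho\in\mathbb R})$, uniformly on compact sets. Jointly with this, $\mathcal P^{-\infty}_n(\cdot,s;\cdot,t)\to\mathcal L^{-\infty}(\cdot,s;\cdot,t)$ uniformly on compact sets, for each fixed $s<t$.*

### 1.2 Main ingredients: boundary influence and Brownian invariance

#### 1.2.1 The influence of the boundary

Measurability is a borderline statement. Cut time into blocks of length $\epsilon$. A geodesic should visit the boundary in about $\epsilon^{-2/3}$ blocks, and resampling the boundary in one of them changes its length by about $\epsilon^{1/3}$. The Efron–Stein inequality then bounds the variance due to the boundary only by a constant.

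We show that with stationary data at both ends, this bound increases under refinement. Being bounded, it becomes sharp at small scales. The equality case forces one of two adjacent blocks to have no influence. This is incompatible with KPZ scaling unless all influences vanish.

#### 1.2.2 Characterization by Brownian invariance

Write $M_{s,t}=M(\cdot,s;\cdot,t)$. Let $\diamond$ denote metric composition, so that $f\diamond M_{s,t}(y)=\sup_x[f(x)+M_{s,t}(x,y)]$. The shared variable ranges over the common domain of the two factors. Let $B^\rho$ be a Brownian motion of diffusivity $2$ and drift $-2\rho$, independent of everything else. We write $f\sim B^\rho$ if $f-f(0)$ has the law of $B^\rho$ on the domain of $f$.

**Theorem 1.5.** *Fix $\rho\in\mathbb R$. Let $M_{s,t}$, for rational $s<t$, be random continuous functions on $[0,\infty)^2$, coupled with $\mathcal L$. Assume the following.*

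1. *(Composition and independence) We have $M_{r,s}\diamond M_{s,t}=M_{r,t}$. The restrictions of $(\mathcal L,M)$ to time intervals with disjoint interiors are independent.*
2. *(Bulk paths) We have $M_{s,t}\ge\mathcal L^{-\infty}_{s,t}$.*
3. *(Brownian invariance) We have $B^\rho\diamond M_{s,t}\sim B^\rho$ and $M_{s,t}\diamond B^\rho\sim B^\rho$, and $\mathbb E[B^\rho\diamond M_{s,t}(0)]\le\rho^2(t-s)$.*

*Then $M_{s,t}=\mathcal L^\rho_{s,t}$ almost surely.*

Unlike [DZ, Theorem 1.15], which we use in the proof, this criterion does not require the transition probabilities of $M$. To prove it, we repeatedly resample the height profile near the boundary. This erases the boundary mechanism and leads to (1.1). Each resampling is an orthogonal projection, so the errors add in squares.

Several earlier ideas enter our arguments. Exchanging time increments between stationary data, and recovering point sources from peaked Brownian data, come from [DZ0, DZ]. Comparing semigroups with a common invariant measure in $L^2$ goes back, in this subject, to [QS]. Influences of time blocks in $\mathcal L$ were studied in [HP], and [GGH] shows that $\mathcal L$ is a two-dimensional black noise.

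### Organization

Section 2 collects the inputs and identifies the bulk. Section 3 proves Theorem 1.1 and Corollary 1.2. Section 4 proves Theorems 1.3 and 1.5, and Section 5 proves Theorem 1.4. Section 6 lists what remains open.

### Notation and conventions

Constants $C,c>0$ may change from line to line. We write $\operatorname{osc}_Jf=\sup_Jf-\inf_Jf$. A function is *finitely supported* if it is real on a nonempty finite set and equals $-\infty$ elsewhere. All $\sigma$-algebras are completed. Since length is upper semicontinuous in $(M,\pi)$, the bulk $M^\circ$ is a measurable function of $M$.

## 2. The bulk of a half-space landscape

### 2.1 Known properties

In addition to the convergence of $\mathcal L_n$ [DV] and of each $\mathcal L_n^\rho$ [DZ], we use the following facts. Here $M$ is either $\mathcal L$ or a $\rho$-landscape.

**(P1)** The function $M$ is continuous and satisfies $M_{r,s}\diamond M_{s,t}=M_{r,t}$. It has independent stationary increments in time, and geodesics between all pairs of points. The rescaling $q^{-1}M(q^2x,q^3s;q^2y,q^3t)$ preserves the law of $\mathcal L$ and turns a $\rho$-landscape into a $q\rho$-landscape. See [DOV] and [DZ, Section 1.1 and Proposition 4.2].

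**(P2)** Fix $b\ge1$ and suppose $\rho\le b$. For all $x,y$ and all $-b\le s<t\le b$,
$$\Big|M(x,s;y,t)+\frac{(x-y)^2}{t-s}\Big|\le\Xi\,(t-s)^{1/4}\log^2(2+|x|+|y|),$$
where $\mathbb P(\Xi>a)\le Ce^{-ca}$ with constants depending only on $b$. The laws of the $\rho$-landscapes with $\rho\le b$ form a tight family. These are weakened forms of [DOV, Corollary 10.7] and [DZ, Proposition 4.10].

**(P3)** For real $\rho$, we have $B^\rho\diamond M_{s,t}\sim B^\rho$ and $M_{s,t}\diamond B^\rho\sim B^\rho$. See [DZ, Lemma 4.12], and [MQR, NQR] for $\mathcal L$, where $B^\rho$ is two-sided.

**(P4)** Let $\rho$ be real. Suppose a random function $N$ on $\mathbb Q^4\cap\mathbb H^2_\uparrow$ satisfies the reverse triangle inequality and has independent time increments. Suppose that for every $u$ finitely supported in $\mathbb Q$, the process $u\diamond N_{s,t}$ has the same finite-dimensional laws as for a $\rho$-landscape. Then $N$ extends continuously to a $\rho$-landscape [DZ, Theorem 1.15].

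**(P5)** Let $(Q^\rho,Q^{\rho'})$ be a subsequential limit of $(\mathcal L_n^\rho,\mathcal L_n^{\rho'})$, with $\rho\le\rho'$. Then $Q^{\rho'}_{s,t}-Q^\rho_{s,t}$ is nonnegative and is largest at $(0,0)$ [DZ, Corollary 3.12]. Also, $\mathbb EQ^\rho_{s,t}(0,0)\to\mathbb EQ^{-\infty}_{s,t}(0,0)$ as $\rho\to-\infty$ [DZ, proof of Corollary 5.2].

### 2.2 Paths that avoid the boundary

For $p=(x,s)$ and $q=(y,t)$ with $x,y>0$, set
$$M^\partial(p;q)=\sup_r\,[M(p;0,r)+M(0,r;q)].$$
Here $r\in(s,t)$ for landscapes and $r\in[s,t]$ for lattice models. By (P2), for bounded times,
$$M(p;q)-M^\partial(p;q)\ge\frac{4xy}{t-s}-C\Xi\log^2(2+x+y).\tag{2.1}$$
When the left side is positive, geodesics avoid the axis, so $M(p;q)=M^\circ(p;q)$. This applies to consecutive points of any sufficiently fine partition of a positive path.

**Lemma 2.1.** *Suppose that $f_n$ satisfies the reverse triangle inequality and converges uniformly on compact sets to a landscape $M$. Then $\limsup f_n^\partial(p;q)\le M^\partial(p;q)$.*

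*Proof.* Uniform convergence handles $r\in[s+\eta,t-\eta]$. For $r\le s+\eta$, use
$$f_n(p;0,r)\le f_n(p;0,s+2\eta)-f_n(0,r;0,s+2\eta).$$
By (P2), the right side is at most $-x^2/(2\eta)+O(1)$ for large $n$, uniformly in $r$. Meanwhile $f_n(0,r;q)$ stays bounded. The case $r\ge t-\eta$ is symmetric. Now take $\eta$ small. ∎

**Proposition 2.2.** *Let $(\mathcal L,Q^\rho,Q^{-\infty})$ be a subsequential limit of $(\mathcal L_n,\mathcal L_n^\rho,\mathcal L_n^{-\infty})$. Almost surely, $(Q^\rho)^\circ=\mathcal L^\circ=Q^{-\infty}$ on $\{x,y>0\}$. The same holds with $\tilde{\mathcal L}_n^\rho$ in place of $\mathcal L_n^\rho$.*

*Proof.* Use a coupling in which the convergence is almost sure. Paths that avoid the diagonal have the same weight in both models, so
$$\mathcal L_n\le\mathcal L_n^\rho\vee\mathcal L_n^\partial,\qquad\mathcal L_n^\rho\le\mathcal L_n\vee(\mathcal L_n^\rho)^\partial.$$
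By Lemma 2.1, $\mathcal L=Q^\rho$ wherever $\mathcal L>\mathcal L^\partial$ and $Q^\rho>(Q^\rho)^\partial$. Lengths can be computed along fine partitions. Hence, by (2.1), every positive path has the same length in $\mathcal L$ and $Q^\rho$. This gives $(Q^\rho)^\circ=\mathcal L^\circ$, and in particular $\mathcal L^\circ\le Q^{-\infty}$.

For the reverse inequality, take $a\in\{1,\frac12,\frac13,\dots\}$ and restrict LPP in $X$ to $\{i-j\ge\lfloor2^{5/3}n^{2/3}a\rfloor\}$. Along a further subsequence these models converge to fields $Q_a$, each distributed as the translate of $Q^{-\infty}$ by $a$. We have $Q_a\le\mathcal L$, and geodesics of $Q_a$ are positive paths. Therefore $Q_a\le\mathcal L^\circ\le Q^{-\infty}$.

As $a\downarrow0$, the fields $Q_a$ increase, and they converge in law to $Q^{-\infty}$ on compact subsets of $\{x,y>0\}$. Since they lie below $Q^{-\infty}$, they converge to it almost surely, uniformly on these sets. ∎

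Thus the bulk of any landscape extends continuously to a $(-\infty)$-landscape. We identify it with this extension. Its restriction to a time interval depends only on the restriction of the landscape to that interval.

## 3. The boundary contributes no randomness

The goal of this section is the following result.

**Proposition 3.1.** *For every $\rho$, the restriction of a $\rho$-landscape to a time interval is a measurable function of its bulk on that interval.*

Most of the work concerns $\rho\in(0,1]$, which we assume until Section 3.4.

### 3.1 An exact identity

A **twin pair** on a time interval consists of two $\rho$-landscapes on that interval which have the same bulk and are conditionally independent given it. Take independent twin pairs $(M^0,M^1)$ on $[0,1]$ and on $[1,2]$. Let $h,g$ be independent copies of $B^\rho$ on $[0,\infty)$. For $a,b\in\{0,1\}$, put
$$K_{ab}=M^a_{0,1}\diamond M^b_{1,2},\qquad F_{ab}=h\diamond K_{ab}\diamond g.$$
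These suprema are attained, by (P2) and the negative drift. Define
$$\Delta_1=F_{10}-F_{00},\qquad\Delta_2=F_{11}-F_{10},\qquad I=F_{11}-F_{10}-F_{01}+F_{00},$$
$$w_p(\rho)=\rho^{-1}\,\mathbb E\big|h\diamond M^1_{0,1}\diamond g-h\diamond M^0_{0,1}\diamond g\big|^p.$$
Lemma 3.3 below shows that $w_p$ is finite.

**Lemma 3.2.** *Let $q=2^{1/3}$ and $q\rho\le1$. Then*
$$\mathbb E|\Delta_1|^p=\mathbb E|\Delta_2|^p=\rho\,w_p(\rho),\qquad\mathbb E|\Delta_1+\Delta_2|^p=q^{p+1}\rho\,w_p(q\rho),\tag{3.1}$$
$$w_2(\rho)-w_2(q\rho)=\frac{\mathbb EI^2}{4\rho}.\tag{3.2}$$

*Proof.* By (P3), $M^b_{1,2}\diamond g\sim B^\rho$ and $h\diamond M^a_{0,1}\sim B^\rho$. Hence each of the four differences $F_{1b}-F_{0b}$ and $F_{a1}-F_{a0}$ has $p$-th absolute moment $\rho w_p(\rho)$.

By metric composition, a landscape on $[0,2]$ is determined by its two independent halves, and so is its bulk. Therefore the concatenations labelled $00$ and $11$ form a twin pair on $[0,2]$, as do those labelled $01$ and $10$. Rescale $[0,2]$ to $[0,1]$. This shows that $F_{11}-F_{00}$ and $F_{10}-F_{01}$ have $p$-th absolute moment $q^p\cdot q\rho\,w_p(q\rho)$.

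For (3.2), take expectations in the algebraic identity
$$(F_{11}-F_{00})^2+(F_{10}-F_{01})^2+I^2=\sum_b(F_{1b}-F_{0b})^2+\sum_a(F_{a1}-F_{a0})^2.\qquad∎$$

### 3.2 Maximizers near the boundary

For $Y\in\mathbb N$, let $\mathscr K_Y$ be the closed set of quadruples $K=(K_{ab})$ of continuous functions on $[0,\infty)^2$ which coincide on $[Y,\infty)^2$ and satisfy
$$|K_{ab}(x,y)+(x-y)^2/2|\le Y+(x+y)^{1/8}.\tag{3.3}$$
Our four concatenations are $\rho$-landscapes with the same bulk. By (P2) and (2.1), the least $Y$ with $K\in\mathscr K_Y$ has all moments bounded uniformly in $\rho\le1$.

For $m\in\mathbb N$, let $A_m$ be the event that some $F_{ab}$ has a maximizer $(x,y)$ with $x\wedge y\le Y$ and $m-1\le x\vee y\le m$. If no $A_m$ occurs, the four values $F_{ab}$ agree. Otherwise (3.3) shows that they differ by at most $C(Y+m)$, where $m$ is the largest index for which $A_m$ occurs.

**Lemma 3.3.** *We have $\mathbb P(A_m\mid K)\le C\rho Ye^{-m/Y}$. Consequently,*
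$$\mathbb E\big[|\Delta_i|^p\mid K\big]\le C_p\,\rho\,Y^{p+2},\qquad w_p(\rho)\le C_p.\tag{3.4}$$

*Proof.* Let $S=h+g$, so that $S/2$ is a standard Brownian motion with drift $-2\rho$. Its maximum $\xi$ and the location $\tau$ of the maximum have joint density
$$4\rho\,\xi(2\pi\tau^3)^{-1/2}e^{-(\xi+2\rho\tau)^2/(2\tau)}.$$
This is at most $4\rho$ times the density at $\tau$ of the time $T_\xi$ when a driftless motion hits $\xi$. Since $\mathbb P(T_\xi\ge t)\le\xi/\sqrt t$, for $r\ge0$ we get
$$\mathbb P\big(S(z)\le r+2z^{1/8}\ \ \forall z\big)\le4\rho\int_0^\infty\mathbb P\big(T_\xi\ge((\xi-r/2)^+)^8\big)\,d\xi\le C\rho(1+r).\tag{3.5}$$

On $A_m$, compare the maximizer with $(z,z)$. By (3.3),
$$S(z)-S(m)\le r_m+2(z-m)^{1/8}\qquad\text{for all }z\ge m,$$
where
$$r_m=\operatorname{osc}_{[0,m]}h+\operatorname{osc}_{[0,m]}g+2Y+4m^{1/8}-\tfrac12((m-1-Y)^+)^2.$$
In particular, $r_m\ge0$. The Markov property and (3.5) bound $\mathbb P(A_m\mid K)$ by $C\rho\,\mathbb E[(1+r_m)\mathbf 1(r_m\ge0)\mid K]$.

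Fix a large constant $C_0$. For $m\le C_0Y$, this bound is at most $C\rho Y$. For $m>C_0Y$, the condition $r_m\ge0$ forces the two oscillations to sum to at least $m^2/10$, so the bound is at most $C\rho e^{-m}$. Summing over $m$ gives (3.4). ∎

### 3.3 The equality case

**Lemma 3.4.** *Suppose that $\mathbb EI^2=o(\rho)$ along a sequence $\rho\downarrow0$. Then $\mathbb E|\Delta_1\Delta_2|=o(\rho)$ along that sequence.*

*Proof.* By (P2), we may assume that $(K,Y)$ converges in law. Fix $(K^*,Y^*)$ in the support of the limit, so that $K^*\in\mathscr K_{Y^*}$. For finitely supported $u,v$, write $F^*_{ab}=u\diamond K^*_{ab}\diamond v$, and let $I^*$ be the corresponding alternating sum.

**Step 1: $I^*=0$.** Choose $R$ to the right of both supports. The process $D=h-g$ is independent of $S=h+g$. Let $E$ be the event that for all $z,z'\ge R$,
$$S(z)-S(R)\le C_1-8z^{1/8},\qquad|D(z)-D(z')|\le C_1+z^{1/8}+(z')^{1/8}+|z-z'|.$$
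We claim that $\mathbb P(E)\ge c\rho$ when $C_1$ is large. The second condition has probability at least $1/2$. For the first, note that $S-S(R)\le1$ on $[R,\infty)$ with probability $1-e^{-2\rho}$. Given this, $(1-S+S(R))/2$ is a diffusion whose drift at $r$ is $2\rho\coth(2\rho r)\ge1/r$. It dominates a three-dimensional Bessel process, which eventually exceeds $z^{1/4}$. The claim follows.

Write $h=(S+D)/2$ and $g=(S-D)/2$. By (3.3), on $E$ we have, for all $K\in\mathscr K_{Y^*}$ and $x,y\ge0$,
$$h(x\vee R)-h(R)+K_{ab}(x,y)+g(y\vee R)-g(R)\le C_2.\tag{3.6}$$

Fix $\eta>0$. Put $u_L(x)=\max_{x'}[u(x')-L|x-x'|]$, and define $v_L$ likewise. Let $E'$ be the event that $h+u_L(0)$ and $g+v_L(0)$ are within $\eta$ of $u_L$ and $v_L$ on $[0,R]$. Let $E''$ be the event that $Y=Y^*$ and $K$ is within $\eta$ of $K^*$ on $[0,R]^2$. The events $E,E',E''$ are independent, and the last two have probabilities bounded below as $\rho\downarrow0$.

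Take $L$ large. Then $u_L(R)$ and $v_L(R)$ are very negative, so on $E\cap E'\cap E''$ the bound (3.6) confines all maximizers to $[0,R]^2$. On this event,
$$|F_{ab}+u_L(0)+v_L(0)-F^*_{ab}|\le4\eta.$$
Hence $|I-I^*|\le16\eta$ with probability at least $c_\eta\rho$. Since $\mathbb EI^2=o(\rho)$ and $\eta$ is arbitrary, $I^*=0$.

**Step 2: $(F^*_{10}-F^*_{00})(F^*_{11}-F^*_{10})=0$.** Fix $\lambda\in\mathbb R$ and a large $z$. Add the point $z$ to both supports, with value $(\lambda-K^*_{00}(z,z))/2=O(z^{1/8})$. The pair $(z,z)$ contributes $\lambda$ to all four maxima. By (3.3), pairs with exactly one coordinate equal to $z$ do not contribute when $z$ is large. Step 1, applied to the new data, gives
$$(F^*_{00}\vee\lambda)+(F^*_{11}\vee\lambda)=(F^*_{01}\vee\lambda)+(F^*_{10}\vee\lambda)\qquad\text{for all }\lambda.$$
Comparing the corners of the two sides shows that $F^*_{10}\in\{F^*_{00},F^*_{11}\}$.

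**Step 3: conclusion.** Let $\Gamma_R(K)$ be the supremum of $|\Delta_1\Delta_2|$ when $h,g$ are replaced by arbitrary data finitely supported in $[0,R]$. This is a continuous function of $K$, and it vanishes at $K^*$ by Step 2. Hence $\Gamma_R(K)\to0$ in probability.

Suppose that no $A_m$ with $m>R$ occurs. Then each $F_{ab}$ is the larger of its maximum over $[0,R]^2$ and the common maximum over $[Y,\infty)^2$. Taking a maximum with a common number only shrinks differences, so $|\Delta_1\Delta_2|\le\Gamma_R(K)$. Lemma 3.3 now gives
$$\rho^{-1}\mathbb E\big[|\Delta_1\Delta_2|\mid K\big]\le CY^2\Gamma_R(K)+CY^4e^{-R/(2Y)}.$$
Since $R$ is arbitrary, the left side tends to $0$ in probability. By (3.4) it is at most $CY^4$, so it is uniformly integrable. ∎

### 3.4 Measurability and joint convergence

*Proof of Proposition 3.1.* **The case $\rho=1$.** Let $\rho_k=q^{-k}$. By (3.2) and (3.4), the sequence $w_2(\rho_k)$ is nondecreasing and bounded. So $\mathbb EI^2=o(\rho_k)$, and Lemma 3.4 applies. By Cauchy–Schwarz and (3.4) with $p=4$,
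$$\mathbb E\big[|\Delta_1\Delta_2|(|\Delta_1|+|\Delta_2|)\big]=o(\rho_k).$$
Expanding $|\Delta_1+\Delta_2|^3\le(|\Delta_1|+|\Delta_2|)^3$ and using (3.1), we get
$$2^{4/3}w_3(\rho_{k-1})\le2w_3(\rho_k)+o(1).$$
Since $w_3$ is bounded, $w_3(\rho_k)\to0$. Then $w_2(\rho_k)\to0$, because $w_2^2\le w_1w_3$. This sequence is nondecreasing and nonnegative, so it vanishes identically.

Thus, at each $\rho_k$, we have $h\diamond M^0_{0,1}\diamond g=h\diamond M^1_{0,1}\diamond g$ almost surely. Conditioning $h,g$ as in Step 1 above, with $u,v$ supported at single points, gives $M^0_{0,1}=M^1_{0,1}$. A random variable that equals its conditionally independent copy is a function of the conditioning. By scaling, every increment of a $1$-landscape over an interval of length $2^{-k}$ is a function of the bulk on that interval. Composition and continuity finish this case.

**General $\rho$.** The case $\rho=-\infty$ is Proposition 2.2. For real $\rho$, take a joint subsequential limit $(Q^r)$ of $(\mathcal L_n^r)$ over $r\in\mathbb Q\cup\{\rho\}$. Passage times are convex and nondecreasing in $1/\alpha=2+2^{2/3}rn^{-1/3}+O(n^{-2/3})$. So $Q^r$ is convex and nondecreasing in $r$.

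Consider an interval $[s,t]$ of small length $\epsilon$, and let $m=\lceil\epsilon^{-1/3}\rceil$. By (P5) and convexity,
$$\sup_{x,y}|Q^\rho_{s,t}-Q^1_{s,t}|\le\frac{|\rho-1|}{m}\,(Q^{2m}_{s,t}-Q^m_{s,t})(0,0).$$
By scaling and (P2), the right side has $L^2$ norm at most $C\epsilon^{2/3}$.

Now divide the time interval of a point $u\in\mathbb H^2_\uparrow$ into $k$ equal blocks, and condition on $Q^1$ on that interval. The increments of $Q^\rho$ over the blocks remain independent. Resampling one of them changes $Q^\rho(u)$ by at most $Ck^{-2/3}$ in $L^2$. By the Efron–Stein inequality, the expected conditional variance of $Q^\rho(u)$ is at most $Ck^{-1/3}$, and is therefore zero. So $Q^\rho$ is a function of $Q^1$, which is a function of $(Q^1)^\circ=(Q^\rho)^\circ$. ∎

The law of $(M,M^\circ)$ is determined by that of $M$. Hence there is a measurable map $\Phi^\rho$ such that
$$M=\Phi^\rho(M^\circ)\quad\text{almost surely, for every $\rho$-landscape }M.\tag{3.7}$$

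*Proof of Theorem 1.1.* Set $\mathcal L^\rho=\Phi^\rho(\mathcal L^\circ)$. By Proposition 2.2 and (3.7), any subsequential limit of $\mathcal L^\rho_n$ or $\tilde{\mathcal L}_n^\rho$, taken jointly with $\mathcal L_n$, equals $\mathcal L^\rho$. This proves parts 2 and 3, and part 1 for any countable set of parameters.

The limit is convex in $\rho$, so it has a jointly continuous version for real $\rho$. By (P5) and the tightness in (P2), $\mathcal L^\rho\to\mathcal L^{-\infty}$ uniformly on compact sets in probability as $\rho\to-\infty$. By monotonicity this holds almost surely. Finally, $\mathcal L_n^\rho$ is monotone in $\rho$ and the limit is continuous. Convergence for $\rho\in\mathbb Q\cup\{-\infty\}$ therefore implies uniform convergence on compact sets. ∎

*Proof of Corollary 1.2.* If $M\le M'$, then $M^\circ\le(M')^\circ$. The two bulks have the same law, so they are equal, and (3.7) applies.

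Suppose instead that $M'-M$ is nonincreasing. By (2.1), a landscape agrees with its bulk at $(x,s;x,t)$ for all large $x$. The field $\mathcal L$ is ergodic under spatial shifts [BSS]. Hence the averages of $M(x,s;x,t)$ and of $M'(x,s;x,t)$ over $x=1,\dots,k$ both converge almost surely to $\mathbb E\mathcal L(0,s;0,t)$. So the infimum of $M'_{s,t}-M_{s,t}$ is $0$, and the first case applies. ∎

## 4. Characterization and the explicit formula

Throughout this section $\rho\in\mathbb R$ is fixed and $B=B^\rho$. We call $M$ **admissible** if it satisfies the hypotheses of Theorem 1.5. We take $\epsilon=1/k!$ and $\delta=\epsilon^{5/8}$.

### 4.1 Locality

**Lemma 4.1.** *The family $\mathcal L^\rho$ is admissible. If $M$ is admissible and $t-s=\epsilon$, then*
$$\mathbb E\sup_{x\ge\delta}|B\diamond M_{s,t}(x)-B\diamond\mathcal L_{s,t}(x)|\le C\epsilon^2.\tag{4.1}$$

*Proof.* The process $z\mapsto\mathcal L(z,0;0,t)+z^2/t$ is stationary [DOV]. Completing the square and rescaling gives $\mathbb E[B\diamond\mathcal L_{0,t}(0)]=\rho^2t+c_0t^{1/3}$ for some $c_0\in\mathbb R$. By (P3), the left side is additive in $t$, so $c_0=0$.

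We claim that for $N\in\{\mathcal L,\mathcal L^\rho\}$, $x\ge0$ and bounded $t-s$,
$$0\le\mathbb E\big[B\diamond N_{s,t}(x)-B\diamond\mathcal L^{-\infty}_{s,t}(x)\big]\le C\exp(-cx(t-s)^{-2/3}).\tag{4.2}$$
By scaling, we may take $t-s=1$ and a bounded parameter. By (P2), outside an event of probability $Ce^{-cx}$, we have $\Xi\le cx$ and the maximizer in $B\diamond N_{s,t}(x)$ is at least $x/2$. Then (2.1) shows that the difference in (4.2) vanishes. Its second moment grows at most polynomially in $x$, again by (P2). Cauchy–Schwarz gives (4.2).

By (P3), the mean of $B\diamond\mathcal L^\rho_{s,t}(x)-B\diamond\mathcal L_{s,t}(x)$ does not depend on $x$. By (4.2) it is zero. The remaining conditions for admissibility of $\mathcal L^\rho$ follow from (P1), (P3) and Section 3.

Now put $H=B\diamond M_{s,t}$ and $H'=B\diamond\mathcal L_{s,t}$. We have $\mathbb EH(x)\le\mathbb EH'(x)$ and $H\ge B\diamond\mathcal L^{-\infty}_{s,t}$. Thus
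$$\mathbb E|H(x)-H'(x)|\le2\,\mathbb E(H'(x)-H(x))^+\le Ce^{-cx\epsilon^{-2/3}}.$$
Both $H$ and $H'$ have Brownian increments. Using a grid of mesh $1/l$, we obtain
$$\mathbb E\sup_{[x,x+1]}|H-H'|\le Cle^{-cx\epsilon^{-2/3}}+Cl^{-1/3}.$$
Take $l=\lceil e^{cx\epsilon^{-2/3}/2}\rceil$ and sum over $x=\delta,\delta+1,\dots$. Since $\delta\epsilon^{-2/3}=\epsilon^{-1/24}$, this proves (4.1). ∎

### 4.2 Resampling near the boundary

For a function $g$, let $E(B,g)$ be the event that
$$B(z)+g(z)-B(\delta)-g(\delta)\le\operatorname{osc}_{[0,\delta]}B+\operatorname{osc}_{[0,\delta]}g\qquad\text{for all }z\in[\delta,2].$$
The point of the next lemma is that its exponent exceeds $3/2$.

**Lemma 4.2.** *If $B'$ is an independent copy of $B$, then*
$$\mathbb E\Big[\big(\operatorname{osc}_{[0,\delta]}B\big)^2\ \mathbb P\big(E(B,B')\mid B\big)^2\Big]\le C\delta^{5/3}.$$

*Proof.* Let $B''$ be a third copy. The squared conditional probability equals the conditional probability of $E(B,B')\cap E(B,B'')$. On this event, the increments of $B+B'$ and $B+B''$ after $\delta$ both stay below $r$ for a unit time. Here $r$ is the sum of the three oscillations on $[0,\delta]$, which is independent of those increments.

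The two motions have correlation $1/2$. After a linear change of variables, we are asking a planar Brownian motion to remain in a wedge of angle $2\pi/3$. Without drift, the exit time has finite moments of all orders below $3/4$ [Sp]. By scaling, the survival probability is at most $Cr^{7/5}$. Girsanov's theorem and Hölder's inequality give the bound $Cr^{4/3}$ with drift. Finally, $\mathbb Er^{10/3}\le C\delta^{5/3}$. ∎

**Proposition 4.3.** *If $M$ is admissible and $s<t$ are rational, then $(B,B\diamond R^\epsilon_{s,t})\to(B,B\diamond M_{s,t})$ in law, as pairs of continuous functions on $[0,\infty)$.*

*Proof.* For ease of notation take $[s,t]=[0,1]$, and set $m=1/\epsilon$. Take the $W_i$ independent of $(\mathcal L,M)$. Given a function $h$, let $\pi_ih$ equal $h$ on $[\delta,\infty)$, and put
$$\pi_ih(\delta-z)=h(\delta)+W_i(z)+2\rho z,\qquad z>0.$$
Starting from $\tilde h_0=\hat h_0=B$, define
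$$\tilde h_{i+1}=(\pi_i\tilde h_i)\diamond M_{t_i,t_{i+1}},\qquad\hat h_{i+1}=(\pi_i\hat h_i)\diamond\mathcal L_{t_i,t_{i+1}}.$$
All these functions are $\sim B$. Both updates are nonexpansive in the uniform norm on $[\delta,\infty)$. By Lemma 4.1, $\mathbb E\sup_{[\delta,\infty)}|\tilde h_m-\hat h_m|\le C\epsilon$.

The second recursion is exactly (1.1), translated in space by $\delta$. Since $\delta\to0$ and $\mathcal L$ is translation invariant, it suffices to show that $(B,\tilde h_m)\to(B,B\diamond M_{0,1})$ in law. Both coordinates have Brownian increments, so finite-dimensional convergence is enough.

**Step 1: reduction to $L^2$.** Fix points $y_j\ge0$ and reals $\kappa_j$, finitely many, and put
$$\Psi^*(h)=\exp\Big(\mathrm i\sum_j\kappa_jh(y_j)\Big),\qquad\kappa=\sum_j\kappa_j.$$
Consider the Hilbert space of functionals of $h:[0,\infty)\to\mathbb R$ satisfying $\Psi(h+c)=e^{\mathrm i\kappa c}\Psi(h)$, with norm $\|\Psi\|^2=\mathbb E|\Psi(B)|^2$. Define
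$$T_i\Psi(h)=\mathbb E\Psi(h\diamond M_{t_i,t_{i+1}}),\qquad\Pi\Psi(h)=\mathbb E\Psi(\pi_ih).$$
By forward invariance, $T_i$ is a contraction. The operator $\Pi$ is the orthogonal projection onto functionals of $h|_{[\delta,\infty)}$. We need to prove that
$$\|\Pi T_0\Pi T_1\cdots\Pi T_{m-1}\Psi^*-T_0T_1\cdots T_{m-1}\Psi^*\|\to0.\tag{4.3}$$

**Step 2: Brownian test data.** Fix $\eta>0$ and let $R=\max_jy_j+3$. Let $G_j$ be independent copies of $B$, each shifted by a constant and conditioned to stay within $1/A$ of
$$x\mapsto-A|x-y_j|-L(x-R+1)^+\qquad\text{on }[0,R].$$
Let $\bar G_j$ equal $G_j$ on $[0,R]$ and $-\infty$ elsewhere. Choose $A\ge1$ so large that $\Psi_m(h)=\mathbb E\exp(\mathrm i\sum_j\kappa_j\,h\diamond\bar G_j)$ is within $\eta$ of $\Psi^*$ in norm, for every $L>0$.

Put $g_{j,i}=M_{t_i,1}\diamond G_j$ and $\bar g_{j,i}=M_{t_i,1}\diamond\bar G_j$, with $g_{j,m}=G_j$ and $\bar g_{j,m}=\bar G_j$. Let $\mathcal G_i$ be the event that $g_{j,l}=\bar g_{j,l}$ on $[0,2]$ for all $j$ and all $l\ge i$.

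We can choose $L$ so that $\mathbb P(\mathcal G_0^c)\le\eta$ for every $\epsilon$. Indeed, for $x\le2$ and $i<m$,
$$\bar g_{j,i}(x)\ge-AR-1+\mathcal L^{-\infty}(x,t_i;x,1).$$
By the reverse triangle inequality, the contribution of $z>R$ to $g_{j,i}(x)$ is at most
$$1-L-\mathcal L^{-\infty}(0,-1;x,t_i)+\sup_{z>R}\big[M_{-1,1}(0,z)+G_j(z)-G_j(R)\big].$$
The last supremum is finite by backward invariance, and its law does not depend on $L$. The two $\mathcal L^{-\infty}$ terms are bounded uniformly in $x$ and $t_i$ by (P2).

Now define
$$\Psi_i(h)=\mathbb E\Big[\mathbf 1_{\mathcal G_i}\exp\Big(\mathrm i\sum_j\kappa_j\,h\diamond\bar g_{j,i}\Big)\Big].$$
By composition and independence, $r_i:=\|\Psi_i-T_i\Psi_{i+1}\|\le\mathbb P(\mathcal G_{i+1}\setminus\mathcal G_i)$. Thus $\sum_ir_i\le\eta$.

**Step 3: the cost of one projection.** Let $B^\flat(x)=B(x\vee\delta)$. The numbers $B\diamond\bar g_{j,i}$ and $B^\flat\diamond\bar g_{j,i}$ differ by at most $\operatorname{osc}_{[0,\delta]}B$. If they differ, one of them exceeds their common supremum over $[\delta,\infty)$. On $\mathcal G_i$, this forces the event $E(B,g_{j,i})$.

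By backward invariance, the law of $g_{j,i}-g_{j,i}(0)$ has a density with respect to that of $B$. This density is bounded by the inverse probability of the conditioning in Step 2. Lemma 4.2 therefore gives
$$\|(1-\Pi)\Psi_i\|^2\le\mathbb E|\Psi_i(B)-\Psi_i(B^\flat)|^2\le C_\eta\delta^{5/3},$$
where $C_\eta$ does not depend on $i$ or $\epsilon$.

**Step 4: summation.** Let $\tilde\Psi_m=\Psi_m$ and $\tilde\Psi_i=\Pi T_i\tilde\Psi_{i+1}$, and put $e_i=\|\tilde\Psi_i-\Psi_i\|$. The decomposition
$$\tilde\Psi_i-\Psi_i=\Pi(T_i\tilde\Psi_{i+1}-\Psi_i)-(1-\Pi)\Psi_i$$
is orthogonal. Hence $e_i^2\le(e_{i+1}+r_i)^2+C_\eta\delta^{5/3}$. By induction,
$$e_0\le\sum_ir_i+(C_\eta m\delta^{5/3})^{1/2}\le\eta+(C_\eta\epsilon^{1/24})^{1/2}.$$
Also $\|\Psi_0-T_0\cdots T_{m-1}\Psi_m\|\le\eta$. So the upper limit of the norm in (4.3) is at most $4\eta$, and $\eta$ is arbitrary. ∎

### 4.3 From Brownian data to point sources

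**Lemma 4.4.** *Let $M^k$ be a sequence of families satisfying conditions 1 and 2 of Theorem 1.5. They need not be continuous, and each rational time need only be allowed for large $k$. Suppose that $(B,B\diamond M^k_{s,t})\to(B,B\diamond\mathcal L^\rho_{s,t})$ in law for all rational $s<t$. Then $M^k\to\mathcal L^\rho$ in probability at every point of $\mathbb Q^4\cap\mathbb H^2_\uparrow$.*

*Proof.* Call $f$ *good* if $f\diamond M^k_{s,t}\to f\diamond\mathcal L^\rho_{s,t}$ in finite-dimensional law for all rational $s<t$.

First let $f$ be continuous on $[0,R)$, tend to $-\infty$ at $R$, and equal $-\infty$ on $[R,\infty)$. For large $L$, condition $\tilde B=B+f(0)$ to be within $1/L$ of $f\vee(-L)$ on $[0,R]$. The assumed convergence survives this conditioning, since the law of $B$ is fixed. Moreover,
$$f\diamond M^k_{s,t}(y)-\tfrac1L\le\tilde B\diamond M^k_{s,t}(y)\le\max\big(f\diamond M^k_{s,t}(y),\,V_k-L\big)+\tfrac1L,$$
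where $V_k=\sup_x[B(x\vee R)-B(R)+M^k_{s,t}(x,y)]$. The variable $V_k$ is independent of the conditioning. It is bounded above in probability, because $V_k\le B\diamond M^k_{s,t}(y)+\max_{[0,R]}|B|$. Also $f\diamond M^k_{s,t}(y)\ge f(0)+\mathcal L^{-\infty}_{s,t}(0,y)$. The same estimates hold for $\mathcal L^\rho$. Letting $k\to\infty$ and then $L\to\infty$ shows that $f$ is good.

Next let $u$ be finitely supported. Choose $\chi\le0$ of the form just considered, vanishing on the support of $u$. With $u_L$ as in Lemma 3.4 and rational $r\in(s,t)$,
$$\big(u\diamond\mathcal L^{-\infty}_{s,r}+\chi\big)\diamond M^k_{r,t}\le u\diamond M^k_{s,t}\le(u_L+\chi)\diamond M^k_{s,t}.$$
The initial condition on the left is good and independent of $M^k_{r,t}$. Hence both outer expressions converge in finite-dimensional law to their analogues for $\mathcal L^\rho$. As $L\to\infty$, the limit on the right decreases to $u\diamond\mathcal L^\rho_{s,t}$. At $y$, the limit on the left is at least
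$$\max_x\big[u(x)+\mathcal L^{-\infty}(x,s;x,r)+\mathcal L^\rho(x,r;y,t)\big],$$
which tends to $u\diamond\mathcal L^\rho_{s,t}(y)$ as $r\downarrow s$. So $u$ is good.

Take a subsequential limit $M$ of $M^k$ on rational points, jointly with $(\mathcal L^{-\infty},\mathcal L^\rho)$. By (P4), $M$ extends to a $\rho$-landscape. It dominates $\mathcal L^{-\infty}$, so it equals $\mathcal L^\rho$ by Corollary 1.2. ∎

*Proof of Theorems 1.3 and 1.5.* By Lemma 4.1, Proposition 4.3 applies to $\mathcal L^\rho$. The kernels $R^\epsilon$ satisfy conditions 1 and 2 on their grids, so Lemma 4.4 gives Theorem 1.3.

If $M$ is admissible, apply Proposition 4.3 to both $M$ and $\mathcal L^\rho$. This shows that $(B,B\diamond M_{s,t})$ and $(B,B\diamond\mathcal L^\rho_{s,t})$ have the same law. Lemma 4.4, for the constant sequence $M$, gives Theorem 1.5. ∎

## 5. The half-space log-gamma polymer

We use two asymptotic results.

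- By [Z1], $\mathcal P_n\to\mathcal L$ in law, uniformly on compact sets. That paper uses row coordinates. Passing to ours moves times by $O(n^{-1/3})$.
- By [BCD, Theorem 1.1], the processes $\mathcal P_n^\rho(0,s;\cdot,t)$ are tight with continuous limit points, for fixed $s<t$ and $\rho\in[-\infty,\infty)$.

The reflection $(i,j)\mapsto(-j,-i)$ reverses paths and preserves the law of the weights. Since endpoint weights are negligible on compact sets, the second result also holds for $\mathcal P_n^\rho(\cdot,s;0,t)$.

Sums over the position of a path on an antidiagonal have $O(n)$ terms. After rescaling they therefore agree with $\diamond$ up to a deterministic error $O(\beta^{-1}\log n)$. We use this without further comment.

### 5.1 Stationarity and path crossing

Let $\rho\in\mathbb R$ and $a=\rho/\beta$. Take independent $U\sim\operatorname{Gamma}^{-1}(\theta+a)$ and $V\sim\operatorname{Gamma}^{-1}(\theta-a)$. Let $B_n^\rho$ be the walk with steps $\log U-\log V$, rescaled like $\mathcal P_n$. Then $B_n^\rho\to B^\rho$ in law, and $\sup_x(|B_n^\rho(x)+2\rho x|-x)$ is tight. Let $h_t$ be the rescaled free energy started from $h_s=B_n^\rho$.

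The next lemma rests on the Burke property of [Se]; see also [BC]. Part 3 adapts an identity of Rains [Ra] and Emrah, Janjigian and Seppäläinen [EJS].

**Lemma 5.1.**

1. *The function $h_t-h_t(0)$ has the law of $B_n^\rho$. There is also a process $\hat B_n^\rho$, with the same limit and tail bound, which is invariant up to constants under the backward evolution.*
2. *Up to an additive constant, the time reversal of $-h$ is the stationary process with parameter $-\rho$.*
3. *Let $\lambda>0$, and let $h^\lambda$ evolve with parameter $\rho$ from $h^\lambda_s=B_n^{\rho+\lambda}$. Then*
$$\mathbb Ee^{\lambda h^\lambda_t(0)}\to\exp\big((t-s)((\rho+\lambda)^3-\rho^3)/3\big).$$

*Proof.* Let $\mathcal Z$ be the unscaled solution. Prescribe it on the staircase $(0,0),(0,-1),(1,-1),\dots$, with independent ratios distributed as $U$ on horizontal edges and as $V$ on vertical edges. By [Se, Lemma 3.2], the map
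$$(U,V,w)\mapsto\big(w(1+U/V),\ w(1+V/U),\ (U^{-1}+V^{-1})^{-1}\big)$$
preserves the product law. It describes a corner flip of the staircase, and its last coordinate is the dual weight $w'$ of the discarded corner.

At the boundary, a horizontal first edge leaving $(j,j)$ is replaced by the vertical edge entering $(j+1,j+1)$. The new ratio is a diagonal weight, which is distributed as $V$. We call the discarded ratio $w'(j,j)$.

By induction, along any down-right path from the diagonal that lies above the staircase, the ratios are independent with the laws of $U$ and $V$. They are independent of the dual weights below the path, which are themselves independent. This proves forward invariance.

We also have
$$\frac1{\mathcal Z(v)}=w'(v)\Big(\frac1{\mathcal Z(v+e_1)}+\frac1{\mathcal Z(v+e_2)}\Big),$$
omitting terms outside the half-space. The diagonal dual weights have law $\operatorname{Gamma}^{-1}(\theta+a)$. This proves part 2.

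For backward invariance, let $\hat{\mathcal Z}$ be the reflected stationary solution. Then $G(v)=\hat{\mathcal Z}(v+e_1)+\hat{\mathcal Z}(v+e_2)$ satisfies $G(u)=\sum_vZ^a(u;v)G(v)$, where $v$ runs over a later antidiagonal. On even antidiagonals, $\log G$ has a fixed law up to constants. It differs from a walk as above by at most $\log 2$ plus the size of one step. Its rescaling is $\hat B_n^\rho$.

For part 3, put $l=\lambda/\beta$ and $m=\lfloor nt\rfloor-\lfloor ns\rfloor$. Tilting the initial law by $\mathcal Z(m,-m)^l$ changes the parameter of the first $m$ steps from $a+l$ to $a$. Under the tilted law, $\mathcal Z(m,m)/\mathcal Z(m,-m)$ is a product of $2m$ independent copies of $V$. Therefore
$$\mathbb E\mathcal Z(m,m)^l=\Big(\frac{\Gamma(\theta+a)\Gamma(\theta-a)}{\Gamma(\theta+a+l)\Gamma(\theta-a-l)}\Big)^m\Big(\frac{\Gamma(\theta-a-l)}{\Gamma(\theta-a)}\Big)^{2m}.$$
The limit follows from $\log\frac{\Gamma(\theta+a)}{\Gamma(\theta-a)}=2\psi(\theta)a+\psi''(\theta)a^3/3+O(a^5)$. ∎

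**Lemma 5.2.** *Let $P,P'$ be the rescaled kernels from time $s$ to time $t$, with diagonal parameters $a\le a'$. For $x_1\le x_2$ and $y_1\le y_2$, both $P'(x_1,y_2)+P(x_2,y_1)$ and $P'(x_2,y_1)+P(x_1,y_2)$ are at most $P'(x_1,y_1)+P(x_2,y_2)$.*

*Proof.* A path from $x_1$ to $y_2$ meets any path from $x_2$ to $y_1$. Exchange their parts after the last common vertex. This map is injective. The part ending at $y_2$ lies strictly to the right of the other, so it avoids the diagonal. Hence the product of weights does not decrease. Summing gives the first bound. For the second, exchange the parts before the first common vertex. ∎

In particular, $P$ satisfies the quadrangle inequality, and $P'-P$ is nonincreasing in both variables.

### 5.2 Convergence at fixed times

**Lemma 5.3.** *Fix $\rho\in\mathbb R$ and $s<t$. The kernels $P=\mathcal P_n^\rho(\cdot,s;\cdot,t)$ are tight, with continuous limit points. For all $R,\Lambda>0$, the variables $\sup_{x\wedge y\le R}[P(x,y)+\Lambda(x+y)]$ are tight.*

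*Proof.* We start with the second claim. Let $P'\ge P$ be the kernel with a large parameter $\rho'$, and set $H'=B_n^{\rho'}\diamond P'$. The quadrangle inequality gives
$$P(0,y)\le P'(0,y)\le P'(0,0)+H'(y)-H'(0).$$
By Lemma 5.1 and [BCD], $\sup_y[P(0,y)+\Lambda y]$ is tight for every $\Lambda$. The same then holds for $P'$. Hence $G=P'\diamond\hat B_n^{\rho'}$ has $G(0)$ tight. The bound $P(x,y)\le G(x)-\hat B_n^{\rho'}(y)$ and backward invariance handle $y\le R$. The case $x\le R$ is symmetric.

For equicontinuity, put $H=B_n^\rho\diamond P$. Let $A$ be the event that $B_n^\rho(R+1)>\max_{[0,R]}B_n^\rho+L$. It is independent of $P$, and its probability is bounded below as $n\to\infty$. For large $L$, [BCD] gives $\operatorname{osc}_{[0,R+1]}P(\cdot,0)<L$ with probability close to $1$.

On these two events, $H(0)$ has a maximizer to the right of $R$. By the quadrangle inequality, so does every $H(y)$. Consequently, for $x\le R$ and $y\le y'\le R$,
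$$P(0,y')-P(0,y)\le P(x,y')-P(x,y)\le H(y')-H(y).$$
The process on the left is asymptotically equicontinuous by [BCD]. So is the process on the right, by Lemma 5.1, and this remains true given $A$. This proves equicontinuity in $y$. Reflection gives it in $x$, and $P(0,0)$ is tight. ∎

We next compare the half-space polymer with the bulk. Splitting paths according to whether they meet the diagonal gives $\mathcal P_n\le(\mathcal P_n^\rho\vee\mathcal P_n^\partial)+o(1)$, for every $\rho\in[-\infty,\infty)$. Consider a coupling in which $\mathcal P_n\to\mathcal L$ almost surely. By Lemma 2.1, $\liminf\mathcal P_n^\rho\ge\mathcal L$ wherever $\mathcal L>\mathcal L^\partial$. Summing along fine partitions of positive paths gives
$$\liminf_n\mathcal P_n^\rho(x,s;y,t)\ge\mathcal L^{-\infty}(x,s;y,t),\qquad x,y>0.\tag{5.1}$$

**Proposition 5.4.** *For $\rho\in\mathbb R$, the kernels $\mathcal P_n^\rho(\cdot,s;\cdot,t)$ with rational $s<t$ converge to $\mathcal L^\rho_{s,t}$, jointly with $\mathcal P_n\to\mathcal L$.*

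*Proof.* Let $(\mathcal L,M)$ be a subsequential limit. We check that $M$ is admissible. Independence is inherited from the lattice. Composition and both invariance properties pass to the limit by Lemma 5.3. Condition 2 follows from (5.1) and continuity.

Finally, Lemma 5.1(3), Fatou's lemma and Jensen's inequality give
$$\mathbb E[B^{\rho+\lambda}\diamond M_{s,t}(0)]\le(t-s)(\rho^2+\rho\lambda+\lambda^2/3).$$
Write $B^{\rho+\lambda}(x)=B^\rho(x)-2\lambda x$ and let $\lambda\downarrow0$. Monotone convergence gives the bound on the mean in condition 3. Now apply Theorem 1.5. ∎

### 5.3 Uniformity in time

*Proof of Theorem 1.4.* Fix $\rho\in\mathbb R$ and write $P=\mathcal P^\rho_n$. Fix $b\in\mathbb N$ and $\eta\in(0,\frac14)$. Let $h$ be the stationary process started at time $-b-1$, and let $J$ be the set of $(y,t)\in[0,b]\times[-b,b]$ with $nt\in\mathbb Z$.

For small rational $\epsilon$, put $t_-=\epsilon\lfloor t/\epsilon\rfloor-\epsilon$ and $t_+=\epsilon\lceil t/\epsilon\rceil+\epsilon$. We round these grid times to the lattice symmetrically about $0$, which does not affect Section 5.2. Call an event *likely* if its probability tends to $1$ as $n\to\infty$ and then $\epsilon\to0$.

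At grid times, $h_t$ converges to $B^\rho\diamond\mathcal L^\rho_{-b-1,t}$. This limit is jointly continuous and grows at most linearly in space, uniformly over the times considered. By Proposition 5.4, Lemma 5.3 and (P2), it is likely that for all $(y,t)\in J$,
$$|h_{t_+}(y)-h_{t_-}(y)|\le\eta,\qquad\sup_{|z-y|>\eta}[h_{t_-}(z)+P(z,t_-;y,t_+)]\le h_{t_-}(y)-2.\tag{5.2}$$
Moreover, for small $\epsilon$ and large $n$, every $(y,t)\in J$ satisfies
$$\mathbb P\big(P(y,t;y,t_+)\ge-\eta\big)\ge\tfrac12.\tag{5.3}$$
To see this, let $m\approx n(t_+-t)$ be the corresponding lattice time. The variable in (5.3) stochastically dominates $(m/n)^{1/3}\mathcal P_m^{-|\rho|}(y',0;y',1)$ for some $y'\le Cb\epsilon^{-2/3}$. Then Proposition 5.4 and (P2) give (5.3).

We claim that it is likely that for all $(y,t)\in J$,
$$h_t(y)\le h_{t_-}(y)+2\eta,\qquad\sup_{|z-y|>\eta}[h_{t_-}(z)+P(z,t_-;y,t)]\le h_{t_-}(y)-1.\tag{5.4}$$
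Stop at the first time $t$ when (5.4) fails, and pick a point $y$ where it does. The event in (5.3) is independent of the past. If it occurs, the reverse triangle inequality shows that (5.2) fails. So (5.4) is at most twice as likely to fail as (5.2), which proves the claim.

By Lemma 5.1(2), the first bound in (5.4) also applies to the time reversal of $-h$. Thus it is likely that $h_t(y)\ge h_{t_+}(y)-2\eta\ge h_{t_-}(y)-3\eta$ on $J$. The second bound in (5.4) then shows that the maximizer $z$ in $h_{t_-}\diamond P_{t_-,t}(y)$ satisfies
$$|z-y|\le\eta,\qquad P(z,t_-;y,t)\ge-\omega.$$
Here $\omega$ is $4\eta$ plus the largest oscillation of $h$, at a grid time, over an interval of length $\eta$ in $[0,b+1]$. It tends to $0$ in probability as $n\to\infty$, $\epsilon\to0$ and $\eta\to0$, in this order.

So every $p\in J$ has a nearby point $p_-$ at an earlier grid time with $P(p_-;p)\ge-\omega$. By reflection, after enlarging $\omega$, it also has a nearby point $p_+$ at a later grid time with $P(p;p_+)\ge-\omega$. For $p,q\in J$ whose times are more than $4\epsilon$ apart,
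$$P(p_+;q_-)-2\omega\le P(p;q)\le P(p_-;q_+)+2\omega.$$
Proposition 5.4 and the continuity of $\mathcal L^\rho$ now give uniform convergence on compact sets. Uniformity in $\rho$ follows from monotonicity.

It remains to treat $P=\mathcal P_n^{-\infty}$. Work in the coupling of (5.1). There $\mathcal P_n^\rho\to\mathcal L^\rho$ in probability for each real $\rho$, since the limit is a function of $\mathcal L$. For small $\eta$,
$$P(0,s;0,t)\ge P(0,s;\eta^2,s+\eta^3)+P(\eta^2,s+\eta^3;\eta^2,t-\eta^3)+P(\eta^2,t-\eta^3;0,t).$$
By [BCD], applied at size $\eta^3n$, the first and last terms are $O(\eta)$ in probability. By (5.1), the negative part of $(P-\mathcal L^{-\infty})(0,s;0,t)$ therefore tends to $0$ in probability. Lemma 5.2 gives, on compact sets and for large $n$,
$$0\le(\mathcal P_n^\rho-P)(x,s;y,t)\le(\mathcal P_n^\rho-P)(0,s;0,t).$$
Let $n\to\infty$ and then $\rho\to-\infty$. ∎

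## 6. Open problems

Theorem 1.5 uses Brownian invariance, whereas [DZ, Problem 8.5] proposes using one-point laws between boundary points. We have not proved that version. The following problem also lies outside our method, because the stationary measure is unknown.

**Problem 6.1.** Replace the exponential diagonal weights by a general light-tailed i.i.d. sequence, shifted to its critical point. Is the limit still $\mathcal L^0$?

Our proof of Proposition 3.1 uses compactness and gives no rate.

**Problem 6.2.** How fast does $\mathbb E(\mathcal L_n^0-\tilde{\mathcal L}_n^0)^2(0,0;0,1)$ decay? The borderline count in Section 1.2.1 suggests a rate slower than any power of $n$.

**Problem 6.3.** Verify the hypotheses of Theorem 1.5 for limits of the half-space KPZ equation and half-space ASEP.
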